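\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\TV}{TV}

\title{Gaussian fluctuations of $\beta$-ensembles with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one-dimensional log-gas at any inverse temperature $\beta>0$,
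with no assumption on its weight. We prove that its smooth additive functionals
are sub-Gaussian on every scale, with a constant that depends only on $\beta$.
This gives rigidity of optimal order. We then prove that the number of particles
in an interval is asymptotically normal if and only if its variance tends to
infinity, which extends the theorem of Costin--Lebowitz and Soshnikov from
$\beta=2$ to all $\beta$. The results pass to all scaling limits, including the
$\beta$-analogues of the process with the confluent hypergeometric kernel.
As an application we obtain central and local limit theorems for the counting
function of a $C^2$ potential with any number of cuts.
\end{abstract}

\section{Introduction}

Fix $\beta>0$. For a positive integer $N$ and a Borel measure $\mu$ on $\R$
consider the probability measure
\begin{equation}\label{eq:ens}
\frac1Z\prod_{1\le i<j\le N}|x_i-x_j|^\beta\prod_{j=1}^N\mu(dx_j),
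\end{equation}
where we assume only that $0<Z<\infty$. We call it a \emph{$\beta$-ensemble}.
A $\beta$-ensemble on the circle $\T=\R/2\pi\Z$ is defined in the same way, with
$|e^{ix_i}-e^{ix_j}|$ in place of $|x_i-x_j|$. The measure $\mu$ may be singular
or discrete, and it may depend on $N$ in any manner.

The weight $(1-e^{ix})^{\bar s}(1-e^{-ix})^s$, $\Re s>-1/2$, gives the circular
Jacobi ensemble, whose scaling limit is the Hua--Pickrell process \cite{LV}.
For $\beta=2$ this is the determinantal process with the confluent hypergeometric
kernel \cite{BO,BNR}. Gorbunov diagonalized that kernel and derived Widom's
trace formula for it \cite{G1}, and then proved that the additive functionals of
the process have Gaussian fluctuations \cite{G2}. Such operator methods do not
exist for general $\beta$, where the known sharp results on fluctuations require
either an exactly solvable weight or a regular potential. Our aim is to show that
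two basic laws of fluctuations hold for every $\beta$ and every $\mu$.

\begin{notation}
For a real function $f$ put $S_f=\sum_jf(x_j)$, and let $\#_I=S_{\I_I}$ be the
number of particles in $I$. We write $\TV(g)$ for the total variation of $g$,
$\sd Y$ for the standard deviation of $Y$, and $\mathcal N$ for a standard normal
variable. The Kantorovich distance $d_1(Y,Y')$ is the supremum of
$|\E F(Y)-\E F(Y')|$ over $1$-Lipschitz functions $F$. An \emph{atom} is a
function with zero integral that is supported on an interval $J$ and bounded by
$1/|J|$. The norm $\|\varphi\|_{H^1}$ of the real Hardy space is the infimum of
$\sum|c_k|$ over the representations $\varphi=\sum c_k\varphi_k$ with atoms
$\varphi_k$. Unless stated otherwise, the constants $C,c>0$ depend only on $\beta$.
\end{notation}

\begin{theorem}\label{th:cov}
For every $\beta$-ensemble on $\R$, every absolutely continuous $f$ with
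$f'\in H^1$ and every $g$ of bounded variation we have
\begin{align}
|\Cov(S_f,S_g)|&\le(3+1/\beta)\,\|f'\|_{H^1}\TV(g),\label{eq:cov}\\
\log\E\,e^{S_f-\E S_f}&\le\tfrac12(3+1/\beta)\,\|f'\|_{H^1}\|f'\|_{L_1}.
\label{eq:subg}
\end{align}
\end{theorem}

Both right-hand sides are invariant under translations and dilations.
So a smooth additive functional has fluctuations $O(1)$ at every point and on
every scale, uniformly in $N$ and $\mu$.

\begin{remark}
The $1/2$-Sobolev norm of Widom's formula cannot be used in \eqref{eq:subg}.
One particle placed at $a$ or $b$ with equal probabilities gives
$\Var S_f=(f(a)-f(b))^2/4$, and that norm does not control this quantity.
\end{remark}

\begin{theorem}\label{th:clt}
For every $\beta$-ensemble on $\R$ or $\T$ and every interval $I$, the
distribution of $\#_I$ is log-concave. If $\sigma=\sd\#_I\ge2$, then
\begin{equation}\label{eq:clt}
d_1\Bigl(\frac{\#_I-\E\#_I}{\sigma},\,\mathcal N\Bigr)
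\le C\sigma^{-1/3}\sqrt{\log\sigma}.
\end{equation}
Consequently, along any sequence of $\beta$-ensembles and intervals, $\#_I$ is
asymptotically normal if and only if $\sigma\to\infty$. In that case
\[
\sup_{n\in\Z}\Bigl|\sigma\,\PP(\#_I=n)
-\frac1{\sqrt{2\pi}}e^{-(n-\E\#_I)^2/2\sigma^2}\Bigr|\to0 .
\]
\end{theorem}

We do not claim that the rate in \eqref{eq:clt} is optimal.
Both theorems are deduced from three lemmata in Section~\ref{sec:outline}.

\subsection{Rigidity}

\begin{corollary}\label{cor:rig}
Let $I\subset\R$ be a bounded interval and let $0<\delta\le|I|/2$. Denote by
$m_\delta$ the mean number of particles within distance $\delta$ of the endpoints
of $I$. Then for every $\beta$-ensemble and all $t>0$
\[
\PP\bigl(|\#_I-\E\#_I|\ge m_\delta+t\bigr)
\le2\exp\Bigl(-\frac{ct^2}{\log(|I|/\delta)}\Bigr).
\]
Suppose that $\E\#_J\le\kappa$ for all intervals $J$ of length $\delta$, and let
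$|I_0|=\ell\delta$, $\ell\ge2$. Then with probability at least $1-1/\ell$ we have
$|\#_I-\E\#_I|\le C(\kappa+\log\ell)$ for all intervals $I\subset I_0$
simultaneously.
\end{corollary}

When the mean density is $O(N)$, take $\delta=1/N$. A bounded interval then has
number variance $O(\log N)$, and the maximal deviation of the counting function
from its mean on such an interval is $O(\log N)$. These orders are attained
already for the Gaussian and circular ensembles.

\subsection{Scaling limits and $C^2$ potentials}

\begin{corollary}\label{cor:lim}
Let a point process on $\R$ be a weak limit of $\beta$-ensembles. Then
\eqref{eq:subg} holds for it for all compactly supported Lipschitz $f$, and so
does Corollary~\ref{cor:rig}. Theorem~\ref{th:clt} holds for bounded intervals
whose endpoints are almost surely not particles.
\end{corollary}

This covers the sine, Airy, Bessel and Hua--Pickrell processes for all $\beta$,
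with constants that do not depend on their other parameters.

The variance in Theorem~\ref{th:clt} can stay bounded, for instance when the
endpoints of $I$ lie in spectral gaps. In the bulk it diverges under a weak
assumption.

\begin{corollary}\label{cor:C2}
Let $V\in C^2(\R)$ have a bounded second derivative and satisfy
$V(x)\ge2(1+\varepsilon)\log(1+|x|)$ for some $\varepsilon>0$. Let
$\mu(dx)=e^{-\beta NV(x)/2}dx$, and let the equilibrium density of $V$ be positive
at a point $a$. Then $\Var\#_{(-\infty,a]}$ is of exact order $\log N$, and
$\#_{(-\infty,a]}$ satisfies the central and the local limit theorems.
\end{corollary}

No assumption is made on the number of cuts or on the behaviour of the
equilibrium measure away from $a$. The corollaries are proved in
Section~\ref{sec:cor}.

\subsection{Related work}

For $\beta=2$ the variable $\#_I$ is a sum of independent Bernoulli variables,
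and its asymptotic normality is the theorem of Costin and Lebowitz \cite{CL} and
Soshnikov \cite{So}. Concentration for arbitrary weights at $\beta=2$ is due to
Breuer and Duits \cite{BD}. These results use the determinantal structure.

For general $\beta$ and regular potentials, the fluctuations of smooth additive
functionals were found by Johansson \cite{J} and, for several cuts, by Shcherbina
\cite{Sh} and Borot and Guionnet \cite{BG}. Bourgade, Erd\H{o}s and Yau proved
rigidity up to a factor $N^\varepsilon$ \cite{BEY}. The work closest to ours is
that of Bourgade, Mody and Pain \cite{BMP}. They proved an optimal local law and
the central limit theorem for the counting function for analytic one-cut
potentials, and they also identified the mean and the variance, which we do not.
For potentials of low regularity, transport inequalities bound the fluctuations
of $S_f$ only by about $\sqrt{N\log N}$ \cite{MM}.

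For exactly solvable weights, the Gaussian behaviour and the variance of the
counting function were studied in \cite{K,KVV,NV}. Sub-Gaussian estimates and
local laws for the sine-$\beta$ process were obtained by Gorbunov for $\beta\le2$
\cite{G3}, and by Bourgade, Sodin and Zeitouni \cite{BSZ}. To our knowledge,
neither of our theorems was known for general $\beta$ and arbitrary $\mu$.

Several of our tools are borrowed. The positive association of ordered
eigenvalues is classical, see \cite{KR}. Exchanging the maximum and the minimum of
two height functions is standard for random surfaces \cite{Shef}. The discrete
Pr\'ekopa--Leindler inequality of \cite{KL,HKS} was applied to log-gases in
\cite{BKM}, in the position variables. We apply it in the height variables, where
it needs no convexity of the potential. The proof of Corollary~\ref{cor:C2}
combines the usual loop equation with a Cram\'er--Rao inequality of
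Mermin--Wagner type. The main new steps are the randomized normalization of the
height function in Subsection~\ref{sec:covproof} and the stopping argument of
Section~\ref{sec:dec}.

\section{Outline of proof}\label{sec:outline}

The logarithm of the density \eqref{eq:ens} is a quadratic function of the
counting function. The weight $\mu$ enters only its linear part, and the
quadratic part is ferromagnetic. We use only inequalities that are insensitive to
the linear part.

\subsection{Reductions}

Let $\Im z>0$. Under the substitution $x=\Re z+\Im z\cdot\tan(\theta/2)$, the
distance $|x-x'|$ equals $|e^{i\theta}-e^{i\theta'}|$ times a function of
$\theta$ times the same function of $\theta'$. These factors can be absorbed in
$\mu$, so a $\beta$-ensemble on $\R$ becomes a $\beta$-ensemble on $\T$. For the
same reason the class of $\beta$-ensembles is preserved by linear fractional
maps. It is also preserved when $\mu$ is replaced by $e^f\mu$ with bounded $f$.

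On $\T$ the measure $\mu$ is finite. Indeed, its support has at least $N$ points,
so infinite mass near one point would force $Z=\infty$. Partition $\T$ into short
arcs and single points, and let $\pi_n$ send each cell to one of its points. We
can do this so that $\pi_n$ tends uniformly to the identity and
$g\circ\pi_n\to g$ pointwise for finitely many given functions $g$ of bounded
variation. The ensemble with the measure $(\pi_n)_*\mu$ is the image under
$\pi_n$ of a measure whose density with respect to $\mu^{\otimes N}$ converges
uniformly to that of the original ensemble. Hence the joint laws and the moments
of the variables $S_g$ converge. It therefore suffices to prove
Lemma~\ref{lem:circle} below, the log-concavity and \eqref{eq:clt} for
\emph{finitely supported} $\mu$.

\subsection{Proof of Theorem~\ref{th:cov}}

\begin{lemma}\label{lem:circle}
For every $\beta$-ensemble on $\T$, every Lipschitz $f$ and every $g$ of bounded
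variation we have
$|\Cov(S_f,S_g)|\le(3+1/\beta)\|f'\|_\infty\TV(g)$.
\end{lemma}

Lemma~\ref{lem:circle} is proved in Section~\ref{sec:heights}. Transfer it to the
line by the substitution above. We have $dx/d\theta=|x-z|^2/(2\Im z)$, and
passing to the circle at most doubles $\TV(g)$. Hence, if
$f(+\infty)=f(-\infty)$, then
\begin{equation}\label{eq:poisson}
|\Cov(S_f,S_g)|\le(3+1/\beta)\TV(g)\,
\sup_{x\in\R}\frac{|f'(x)|\,|x-z|^2}{\Im z}.
\end{equation}
If $f'$ is an atom on $J$, take for $z$ the centre of $J$ plus $i|J|/2$. The
supremum is then at most $1$. An atomic decomposition of $f'$ integrates to a
uniformly convergent series, so \eqref{eq:cov} follows by summation.

The second derivative of $t\mapsto\log\E e^{tS_f}$ is the variance of $S_f$ in
the ensemble with the measure $e^{tf}\mu$. Bounding it by \eqref{eq:cov} and
integrating twice gives \eqref{eq:subg}. In the same way, on $\T$,
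\begin{equation}\label{eq:subgT}
\log\E\,e^{S_f-\E S_f}\le C\|f'\|_\infty\|f'\|_{L_1}.
\end{equation}

\subsection{Proof of Theorem~\ref{th:clt}}

\begin{lemma}\label{lem:logc}
Consider a $\beta$-ensemble on $\T$ with finitely supported $\mu$.
For an arc $I$ the probabilities $p_n=\PP(\#_I=n)$ satisfy
$p_ip_j\le p_{\lfloor(i+j)/2\rfloor}\,p_{\lceil(i+j)/2\rceil}$.
For $g$ of bounded variation,
\[
\|S_g-\E S_g\|_{L_4}\le C\bigl(\sd S_g+\TV(g)\bigr).
\]
\end{lemma}

Lemma~\ref{lem:logc} is proved in Section~\ref{sec:heights}. Its first part is
the asserted log-concavity.

Now let $\mu$ be finitely supported. Move the endpoints of $I$ off the support
without changing $\#_I$, and apply a linear fractional map. We may then assume
that the ensemble is on $\R$ and that $\#_I=H(0)$, where $H(x)=\#_{(-\infty,x]}$.
For $j\in\Z$ put
\[
A_j=8^{-j}\int_{8^j}^{2\cdot8^j}H(x)\,dx ,
\]
and let $\F_j$ be generated by the particles with $|x|>8^j$. The variable $A_k$
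is $\F_j$-measurable for $k\ge j$. We have $A_j=N$ for large positive $j$ and
$A_j=\#_I$ for large negative $j$. Each difference $A_i-A_j$ equals $S_f$ up to a
constant, with $\TV(f)\le2$. If $j=i+1$, then $f'/15$ is an atom, so
\begin{equation}\label{eq:step}
\sd(A_i-A_{i+1})\le C.
\end{equation}
The next lemma says that small scales are almost independent of large ones.

\begin{lemma}\label{lem:dec}
Let $i<j$ and $\xi=A_i-A_j$. There is an $\F_j$-measurable variable $\Delta$ with
$\|\Delta\|_{L_2}\le C\sqrt{\log(2+\sd\xi)}$ such that for all $1$-Lipschitz $F$
\[
\bigl|\E[F(\xi)\mid\F_j]-\E F(\xi)\bigr|\le\Delta .
\]
\end{lemma}

See Section~\ref{sec:dec} for the proof. We now derive \eqref{eq:clt}. Its
left-hand side is at most $2$, so we may assume that $\sigma$ is large. Put
$L=\sigma^{2/3}$ and $\ell=\sqrt{\log\sigma}$.

\emph{Blocks.} Choose $j_0$ with $A_{j_0}=N$. Given $j_{m-1}$, let $j_m$ be the
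largest $j<j_{m-1}$ with $\sd(A_j-A_{j_{m-1}})\ge L$. If there is no such $j$,
take any $j_m<j_{m-1}$ with $A_{j_m}=\#_I$, put $k=m$ and stop. The procedure
terminates, because $A_j$ does not depend on $j$ for large negative $j$. Let
$Y_m$ be $A_{j_m}-A_{j_{m-1}}$ minus its mean, and let $T_m=Y_1+\dots+Y_m$. Then
$T_k=\#_I-\E\#_I$. By \eqref{eq:step} we have $\sd Y_m\le L+C$ for all $m$, and
$\sd Y_m\ge L$ for $m<k$.

Put $R_m=\E[Y_m\mid\F_{j_{m-1}}]$. Lemma~\ref{lem:dec} gives
$\|R_m\|_{L_2}\le C\ell$. The variables $Y_m-R_m$ are martingale differences, so
they are orthogonal, and
\begin{equation}\label{eq:sums}
\Bigl|\sd T_m-\Bigl(\sum_{n\le m}\Var Y_n\Bigr)^{1/2}\Bigr|\le Cm\ell .
\end{equation}

\emph{The number of blocks.} For $m<k$ write
$T_m=\E[T_k\mid\F_{j_m}]-\E[T_k-T_m\mid\F_{j_m}]$. Applying Lemma~\ref{lem:dec}
to the last term, we get
\[
\sd T_m\le\sigma+C\sqrt{\log(2+\sigma+\sd T_m)} .
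\]
Hence $\sd T_m\le2\sigma$. If $m=\lceil25\sigma^{2/3}\rceil$ were less than $k$,
then \eqref{eq:sums} would give $\sd T_m\ge5\sigma-C\sigma^{2/3}\ell>2\sigma$.
Therefore $k\le C\sigma^{2/3}$. By \eqref{eq:sums} the number
$s=(\sum_{m\le k}\Var Y_m)^{1/2}$ satisfies $|s-\sigma|\le C\sigma^{2/3}\ell$.

\emph{Comparison with independent variables.} Let $\tilde Y_m$ be copies of $Y_m$,
independent of each other and of the ensemble. Replace
$Y_k,Y_{k-1},\dots,Y_1$ by their copies one at a time. Since $T_{m-1}$ is
$\F_{j_{m-1}}$-measurable, Lemma~\ref{lem:dec} shows that each replacement costs
at most $C\ell$ in the distance $d_1$. Thus
$d_1(T_k,\sum\tilde Y_m)\le Ck\ell$. Lemma~\ref{lem:logc} gives
$\E|Y_m|^3\le CL^3$, and Esseen's inequality \eqref{eq:esseen} gives
$d_1(\sum\tilde Y_m,s\mathcal N)\le CkL^3/s^2\le CL$. Altogether
$d_1(T_k,\sigma\mathcal N)\le C\sigma^{2/3}\ell$, which is \eqref{eq:clt}.

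If $\sigma$ is bounded along a subsequence, then the normalized variables lie on
lattices whose spacing is bounded below, so they cannot converge to $\mathcal N$.
The local limit theorem follows from log-concavity and Bender's theorem (see the
Appendix). This proves Theorem~\ref{th:clt}.

\subsection{Structure of the paper}

Section~\ref{sec:heights} introduces height functions and proves
Lemmata~\ref{lem:circle} and~\ref{lem:logc}. Section~\ref{sec:dec} proves
Lemma~\ref{lem:dec}, and Section~\ref{sec:cor} proves the corollaries. The
classical inequalities that we use are stated in the Appendix.

\section{Height functions}\label{sec:heights}

In this section and the next the support of $\mu$ is a finite set $\A\subset\T$.
The components of $\T\setminus\A$ are called \emph{gaps}. A \emph{height function}
of an $N$-point subset of $\A$ is a right-continuous function $h\colon\R\to\Z$
that jumps by one at the particles, repeated periodically, and is constant
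elsewhere. It is unique up to an additive integer, and $h(x+2\pi)=h(x)+N$. By
recording the values on $\A\cap[0,2\pi)$ we regard the set $\HH$ of all height
functions as a subset of $\Z^{|\A|}$. If $h,h'\in\HH$, then $h-h'$ is periodic
with jumps $\pm1$, and $\HH$ contains
\[
h\wedge h',\qquad h\vee h',\qquad
h^-=\Bigl\lfloor\frac{h+h'}2\Bigr\rfloor,\qquad
h^+=\Bigl\lceil\frac{h+h'}2\Bigr\rceil .
\]
Let $W(h)$ be the unnormalized probability of the configuration of $h$, and put
$W=0$ outside $\HH$. Summation by parts gives, for Lipschitz $f$ and for $g$ of
bounded variation,
\begin{equation}\label{eq:parts}
S_f=\mathrm{const}-\int_0^{2\pi}f'h\,dx,\qquad
S_g=\mathrm{const}+\sum_{a\in\A}c_ah(a),\quad\sum_a|c_a|\le\TV(g).
\end{equation}
Put $J(t)=1/(4\sin^2(t/2))$, so that $J\ge1/4$.

\begin{lemma}\label{lem:exch}
Let $h_0$, $h_0+w$, $h_0+v$ and $h_0+w+v$ belong to $\HH$, where $w$ and $v$ have
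disjoint closed supports. Then
\[
\frac{W(h_0)\,W(h_0+w+v)}{W(h_0+w)\,W(h_0+v)}
=\exp\Bigl(\beta\iint_{\T^2}w(x)v(y)J(x-y)\,dx\,dy\Bigr).
\]
\end{lemma}

\begin{proof}
Let $n_a\in\{0,1\}$ be the occupation numbers, and let
$\omega(t)=\log|2\sin(t/2)|$. Then
\[
\log W=\frac\beta2\sum_{a\ne b}\omega(a-b)\,n_an_b+\sum_an_a\log\mu(\{a\}).
\]
The linear part cancels in the ratio. The logarithm of the ratio is therefore
$\beta\iint\omega(x-y)\,dw(x)\,dv(y)$. The supports are disjoint, so we may
integrate by parts in both variables. It remains to note that $\omega''=-J$.
\end{proof}

Let $u=h-h'$. Its positive and negative parts $u_+$ and $u_-$ have disjoint closed
supports, since the jumps of $u$ are $\pm1$. Taking $h_0=h\wedge h'$ we obtain
\begin{equation}\label{eq:lattice}
W(h\wedge h')\,W(h\vee h')\ge W(h)\,W(h')
\exp\Bigl(\frac\beta4\int_\T u_+\int_\T u_-\Bigr).
\end{equation}

\subsection{Proof of Lemma~\ref{lem:circle}}\label{sec:covproof}

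Put $M(h)=\frac1{2\pi}\int_0^{2\pi}h\,dx$ and $\lambda=\pi^2\beta/2$. For
$r\in\R$ let $Q_r$ be the probability measure on $\HH$ proportional to
\begin{equation}\label{eq:lift}
W(h)\,e^{-\lambda(M(h)-r)^2}.
\end{equation}
When $(h,h')$ is replaced by $(h\wedge h',h\vee h')$, the product of the two
Gaussian factors is multiplied by $\exp(-2\lambda M(u_+)M(u_-))$. By the choice of
$\lambda$ this is exactly the reciprocal of the exponential in
\eqref{eq:lattice}. So $Q_r$ satisfies the hypothesis of the FKG inequality, and
its covariance satisfies
\begin{equation}\label{eq:fkg}
\Cov_r(h(x),h(y))\ge0\qquad\text{for all }x,y.
\end{equation}
Let $m_r(x)$ be the mean of $h(x)$ under $Q_r$. Since $W(h+1)=W(h)$, we have
$m_{r+1}=m_r+1$. Also $\partial_rm_r(x)=2\lambda\Cov_r(h(x),M)\ge0$. Therefore
\begin{equation}\label{eq:sumrule}
\int_0^1\Cov_r(h(x),M)\,dr=\frac1{2\lambda},\qquad
m_0\le m_r\le m_0+1\quad\text{for }0\le r\le1 .
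\end{equation}

Now sample a pair $(h,r)\in\HH\times[0,1)$ with density proportional to
\eqref{eq:lift}. Summing over the integer shifts of $h$ and integrating over $r$
produces a constant Gaussian integral. So the configuration of $h$ is distributed
as the original ensemble. Given $r$, the law of $h$ is $Q_r$. Given the
configuration, the density of $r$ is
\[
\sqrt{\lambda/\pi}\,\sum_{n\in\Z}e^{-\lambda(M+n-r)^2}\le1+\sqrt{\lambda/\pi},
\]
and hence the unconditional density of $r$ obeys the same bound.

By the law of total covariance,
\[
\Cov\Bigl(h(x),\int_0^{2\pi}\!f'h\Bigr)
=\E\Cov_r\Bigl(h(x),\int_0^{2\pi}\!f'h\Bigr)
+\Cov\Bigl(m_r(x),\int_0^{2\pi}\!f'm_r\Bigr).
\]
By \eqref{eq:fkg} and \eqref{eq:sumrule}, the modulus of the first term is at most
\[
2\pi\|f'\|_\infty\,\E\Cov_r(h(x),M)
\le\frac\pi\lambda\bigl(1+\sqrt{\lambda/\pi}\bigr)\|f'\|_\infty .
\]
Each $m_r(y)$ takes values in an interval of length one, so the modulus of the
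second term is at most $\frac14\|f'\|_{L_1}\le\frac\pi2\|f'\|_\infty$. Finally,
\[
\frac2{\pi\beta}+\sqrt{\frac2{\pi\beta}}+\frac\pi2\le3+\frac1\beta ,
\]
and the lemma follows from \eqref{eq:parts}.\qed

\subsection{Proof of Lemma~\ref{lem:logc}}

We first show that
\begin{equation}\label{eq:mid}
W(h)\,W(h')\le W(h^-)\,W(h^+).
\end{equation}
Suppose that an integer $n$ lies strictly between $\min u$ and $\max u$, where
$u=h-h'$. Replace $(h,h')$ by $(h\wedge(h'+n),\,(h-n)\vee h')$. This keeps
$h+h'$, and by \eqref{eq:lattice} it does not decrease the product of the
weights. The difference becomes $n-|u-n|$, which has a smaller oscillation. After
finitely many steps the oscillation is at most one. Since the difference has the
parity of $h+h'$, the two functions then coincide with $h^-$ and $h^+$, up to
order and additive integers. This proves \eqref{eq:mid}.

We may assume that the endpoints $x_0<x_1$ of $I$ are not in $\A$. Restrict to
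height functions with $h(x_0)=0$. They are in bijection with configurations, and
they are preserved by $(h,h')\mapsto h^\pm$. For them $\#_I=h(x_1)$. Apply
Theorem~\ref{th:four}(b) to $W$ multiplied by the indicators of the events that
$h(x_1)$ equals $i$, $j$, $\lfloor(i+j)/2\rfloor$ and $\lceil(i+j)/2\rceil$. This
gives the first claim.

Since $h^++h^-=h+h'$ and $0\le h^+-h^-\le1$, formula \eqref{eq:parts} shows that
$S_g(h^\pm)$ differs from $(S_g(h)+S_g(h'))/2$ by at most $\TV(g)/2$. Put
$b=\sd S_g+\TV(g)$ and $\Phi(t)=\PP(S_g-\E S_g\ge t)$. We may assume $b>0$.
Theorem~\ref{th:four}(b) gives
\[
\Phi(t)\,\Phi(-2b)\le\Phi(t/2-2b)^2 .
\]
By Chebyshev's inequality, $\Phi(-2b)\ge3/4$ and $\Phi(4b)\le1/16$. For
$t_n=(2^{n+3}-4)b$ we get $\frac43\Phi(t_{n+1})\le(\frac43\Phi(t_n))^2$, whence
$\Phi(t_n)\le12^{-2^n}$. The same holds for $-g$, and the moment bound
follows.\qed

\section{Decoupling of scales}\label{sec:dec}

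In this section we prove Lemma~\ref{lem:dec}. Pass to the circle by
$x=8^j\tan(\theta/2)$. Then $\F=\F_j$ is generated by the particles in the arc
$(\pi/2,3\pi/2)$, and
\[
\xi=\int h\,d\nu-A(h),\qquad A(h)=\int h\,d\alpha .
\]
Here $\nu$ and $\alpha$ are absolutely continuous probability measures. The
support of $\nu$ lies in $(-\pi/4,\pi/4)$, because
$2\cdot8^{i-j}\le1/4<\tan(\pi/8)$. The measure $\alpha$ is supported on
$[\pi/2,3\pi/2]$ and has density at most $5/2$.

Take two independent copies of the ensemble, with height functions normalized by
$h(\pi/2)=h'(\pi/2)=0$, and let $\xi,\xi'$ be the corresponding variables. Fix
$D\ge1$ and put
\[
u=h-h',\qquad K=\lceil A(u)+D\rceil .
\]
We reveal both copies on a growing arc until its effect on the remaining part is
to push $u$ below $K$. The endpoints of the arc are chosen as in Riesz's rising
sun lemma.

\emph{Step 1: the stopping points.} Let $q$ be the largest point of
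$[\pi/4,\pi/2]$, and $p$ the smallest point of $[3\pi/2,7\pi/4]$, such that
\begin{equation}\label{eq:sun}
\int_q^t(K-u)\ge0\quad\text{for }t\in[q,3\pi/2],\qquad
\int_t^p(K-u)\ge0\quad\text{for }t\in[\pi/2,p].
\end{equation}
Let $B$ be the event that $q$ or $p$ does not exist. Put
\[
\Omega=\sup_{\pi/4\le t<t'\le7\pi/4}\Bigl|\int_t^{t'}(u-A(u))\Bigr| .
\]
Suppose that $\Omega\le\pi D/4$. Then $\int_{\pi/4}^t(K-u)\ge0$ for all
$t\in[\pi/2,3\pi/2]$. Hence a point of $[\pi/4,\pi/2]$ at which the primitive of
$K-u$ is minimal satisfies the first condition in \eqref{eq:sun}. So $q$ exists,
and similarly $p$ exists.

By \eqref{eq:parts}, the variable $\int_t^{t'}(h-A(h))$ equals $S_f$ up to a
constant, with $\|f'\|_\infty\le C$ and $\|f'\|_{L_1}\le2(t'-t)$. The bound
\eqref{eq:subgT} and Dudley's inequality therefore give
\begin{equation}\label{eq:bad}
\PP(B)\le\PP(\Omega>\pi D/4)\le Ce^{-cD^2}.
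\end{equation}

Outside $B$, call a gap \emph{revealed} if it meets $(q,p)$, and \emph{hidden}
otherwise. Let $\G$ be generated by $B$, by $q$, $p$ and the values of $h,h'$ on
the revealed gaps outside $B$, and by both configurations on $B$. Then
$\F\subset\G$, and $K$ is $\G$-measurable. The event $\{q=q_0,\,p=p_0\}$ is
determined by the restrictions of $h,h'$ to $(q_0,p_0)$. So, outside $B$ and given
$\G$, the functions $h$ and $h'$ are independent. Each has law proportional to
$W$ with its revealed values frozen.

\emph{Step 2: domination.} Condition on $\G$ outside $B$. Call the two gaps that
contain the points just to the right of $q$ and just to the left of $p$ the
\emph{boundary} gaps. By \eqref{eq:sun} we have $u\le K$ on them. They are the
only revealed gaps that can be adjacent to a hidden gap or meet $(p-2\pi,q)$.

Let $h,h'$ be any height functions with the given revealed values. Put
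$w=(u-K)_+$ on the hidden gaps and $w=0$ on the revealed ones. On the hidden and
boundary gaps we have $h-w=h\wedge(h'+K)$ and $h'+K+w=h\vee(h'+K)$. Hence $h-w$
and $h'+w$ are height functions with the same revealed values as $h$ and $h'$.

Put $v=K-u+w$. Then $v=K-u$ on $(q,p)$ and $v\ge0$ on the rest of the circle.
Also $v=0$ on every gap where $w>0$ and on the gaps adjacent to it. So
Lemma~\ref{lem:exch} applies with $h_0=h-w$, and gives
\[
\log\frac{W(h-w)\,W(h'+w)}{W(h)\,W(h')}
\ge\beta\int_{p-2\pi}^{q}w(x)\int_q^p(K-u(y))\,J(x-y)\,dy\,dx .
\]
For $x\in(p-2\pi,q)$ we have $x+\pi\in(\pi/2,3\pi/2)$. The positive function
$y\mapsto J(x-y)$ decreases on $[q,x+\pi]$ and increases on $[x+\pi,p]$. On the
first of these intervals it is thus a mixture of indicators of intervals $[q,t]$,
and on the second a mixture of indicators of intervals $[t,p]$. By \eqref{eq:sun}
the inner integral is nonnegative. Therefore
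\[
W(h)\,W(h')\le W(h-w)\,W(h'+w).
\]
This is Holley's condition for the hidden values of $h$ and of $h'+K$. So, given
$\G$, the former are stochastically dominated by the latter. On the revealed gaps
that meet the support of $\nu$ we have $h\le h'+K$ surely. Since $K-A(u)\le D+1$,
every increasing $1$-Lipschitz function $F$ satisfies
\[
\E[F(\xi)\mid\G]\le\E[F(\xi'+D+1)\mid\G]\le\E[F(\xi')\mid\G]+D+1
\qquad\text{outside }B.
\]

\emph{Step 3: conclusion.} On $B$ we bound $F(\xi)-F(\xi')$ by $|\xi-\xi'|$.
Conditioning on $\F$, which depends only on the first copy, we obtain
\[
\E[F(\xi)\mid\F]-\E F(\xi)\le D+1+\E\bigl[\,|\xi-\xi'|\,\I_B\mid\F\bigr].
\]
Exchanging the two copies gives the opposite bound, with an event $B'$ of the same
probability in place of $B$. Every $1$-Lipschitz function is a difference of two
increasing $1$-Lipschitz functions. So the inequality of the lemma holds with
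\[
\Delta=2(D+1)+2\,\E\bigl[\,|\xi-\xi'|\,\I_{B\cup B'}\mid\F\bigr].
\]
By the Cauchy--Schwarz inequality, Lemma~\ref{lem:logc} and \eqref{eq:bad},
\[
\|\Delta\|_{L_2}\le CD+C(1+\sd\xi)\,e^{-cD^2}.
\]
It remains to take $D$ equal to a large multiple of $\sqrt{\log(2+\sd\xi)}$.\qed

\section{Proof of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:rig}]
Choose trapezoidal functions $f_-\le\I_I\le f_+$ with slopes $\pm1/\delta$, which
differ from $\I_I$ only within distance $\delta$ of the endpoints. Then
$|\E S_{f_\pm}-\E\#_I|\le m_\delta$ and $\|f_\pm'\|_{L_1}=2$. If $J\subset J'$ are
intervals with $|J'|\le2|J|$, then $\I_J/|J|-\I_{J'}/|J'|$ is twice an atom.
Telescoping gives $\|f_\pm'\|_{H^1}\le C\log(|I|/\delta)$. The first claim now
follows from \eqref{eq:subg} and Markov's inequality.

For the second claim, apply the first with $\delta/2$ and $t=C\log\ell$ to the
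$O(\ell^2)$ intervals with endpoints on a grid of step $\delta$ that covers $I_0$.
Every interval $I\subset I_0$ lies between two such intervals, the smaller one
possibly empty, whose mean counts differ by at most $2\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lim}]
Let $f\ge0$ be Lipschitz with compact support. Along the sequence of ensembles the
variables $S_f$ converge in law and have bounded variances, so their means are
bounded. By \eqref{eq:subg} all their exponential moments are bounded. Such
variables dominate the number of particles in any bounded set. Hence the moments,
the exponential moments and the distances $d_1$ in question all converge. The
proof of Corollary~\ref{cor:rig} used only \eqref{eq:subg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C2}]
In this proof the constants may also depend on $V$ and $a$, and $N$ is large.
Write $\psi[x,y]=(\psi(x)-\psi(y))/(x-y)$. We use the following facts from
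\cite[Section~2]{PS}. The mean empirical measure converges weakly to the
equilibrium measure $\varrho(x)dx$, where
\[
\varrho=\frac1{2\pi}\bigl(4Q-V'^2\bigr)_+^{1/2},\qquad
Q(x)=\int V'[x,y]\,\varrho(y)\,dy .
\]
Moreover, the probability of finding a particle outside a certain fixed compact
interval is exponentially small in $N$.

For a rational function $\psi$ that has no real poles and vanishes at infinity,
put $\partial_\psi=\sum_j\psi(x_j)\partial_{x_j}$ and
\[
\Xi_\psi=\frac{\beta N}2S_{V'\psi}-S_{\psi'}-\beta\sum_{i<j}\psi[x_i,x_j].
\]
Integration by parts gives $\E\,\partial_\psi F=\E\,F\,\Xi_\psi$ for bounded $C^1$
functions $F$ with bounded $\partial_\psi F$. In particular $\E\,\Xi_\psi=0$. A
direct differentiation shows that
\[
\partial_\psi\Xi_\psi=\Xi_{\psi\psi'}+S_{\psi'^2}
+\frac{\beta N}2S_{V''\psi^2}+\beta\sum_{i<j}\psi[x_i,x_j]^2 .
\]
For real $\psi$, taking $F=\Xi_\psi$ and $F=S_f$, we obtain
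\begin{equation}\label{eq:CR}
\E\,\Xi_\psi^2\le CN\,\E S_{\psi^2}+C\,\E\sum_{i,j}\psi[x_i,x_j]^2,\qquad
\bigl(\E S_{\psi f'}\bigr)^2\le\Var S_f\cdot\E\,\Xi_\psi^2 .
\end{equation}

\emph{The density near $a$.} Let $z=a+i\eta$, $G=\sum_j(z-x_j)^{-1}$ and
$\gamma=\E G/N$. By \eqref{eq:poisson} we have $\E|G-\E G|^2\le C\eta^{-2}$. The
identity $\E\,\Xi_\psi=0$ for $\psi(x)=(z-x)^{-1}$ therefore reads
\[
\gamma^2-V'(a)\gamma+\frac1N\,\E\sum_jV'[x_j,a]\,\frac{x_j-a}{x_j-z}
=O\Bigl(\frac1{(N\eta)^2}+\frac{|\gamma|}{N\eta}\Bigr).
\]
The third term on the left tends to $Q(a)$ as $N\to\infty$ and $\eta\to0$. Indeed,
$V'[\,\cdot\,,a]$ is bounded and continuous, and the limit measure gives no mass
to $a$. Since $\varrho(a)>0$, the roots of $\gamma^2-V'(a)\gamma+Q(a)$ are not
real. Hence there are constants $\tau$ and $\bar\eta$ such that $|\gamma|\le C$
and $|\Im\gamma|\ge c$ for $\eta_0:=\tau/N\le\eta\le\bar\eta$. For these $\eta$
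the variable $Y(\eta)=|\Im G|=\sum_j\eta/|x_j-z|^2$ satisfies
\begin{equation}\label{eq:dens}
\E Y(\eta)\ge cN,\qquad\|Y(\eta)\|_{L_2}\le CN .
\end{equation}

\emph{The lower bound.} Fix a large constant $\Lambda$. Put
$\eta_l=\Lambda^l\eta_0$, and let $m$ be the largest index with
$\eta_m\le\bar\eta$, so that $m$ is of order $\log N$. Put
\[
r_l(x)=\frac1{|x-a-i\eta_l|},\qquad\psi=\sum_{l=1}^m\eta_l^2r_l^2,\qquad
f(x)=\arctan\frac{x-a}{\eta_0}.
\]
Since $f'=\eta_0r_0^2$, partial fractions and \eqref{eq:dens} give
\[
\E S_{\psi f'}=\sum_{l=1}^m\frac{\eta_l^2}{\eta_l^2-\eta_0^2}
\Bigl(\E Y(\eta_0)-\frac{\eta_0}{\eta_l}\,\E Y(\eta_l)\Bigr)\ge cmN .
\]
Next, $\eta_l^2r_l^2=\eta_l\Im(x-a-i\eta_l)^{-1}$, so
$|\psi[x,y]|\le\sum_l\eta_lr_l(x)r_l(y)$. For $l\le l'$, comparing $|x-a|$ with
the scales $\eta_l,\dots,\eta_{l'}$ shows that
$r_lr_{l'}\le C\eta_{l'}^{-1}\sum_{n=l}^{l'}\eta_nr_n^2$. By \eqref{eq:dens},
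\[
\E\sum_{i,j}\psi[x_i,x_j]^2
\le2\sum_{l\le l'}\eta_l\eta_{l'}\,\E\bigl(S_{r_lr_{l'}}\bigr)^2
\le CN^2\sum_{l\le l'}\Lambda^{l-l'}(l'-l+1)^2\le CN^2m .
\]
Also $\E S_{\psi^2}\le2\sum_{l\le l'}\eta_l\,\E Y(\eta_l)\le CN$. Thus
\eqref{eq:CR} yields $\Var S_f\ge cm$.

Write $f/\pi+1/2-\I_{(a,\infty)}=g_1+g_2$, where $g_2$ is continuous, equals the
left-hand side for $|x-a|\ge\eta_0$, and is linear for $|x-a|\le\eta_0$. Then
$|g_2'|\le C\eta_0r_0^2$ and $g_2(\pm\infty)=0$, so $\sd S_{g_2}\le C$ by
\eqref{eq:poisson}. Further, $|S_{g_1}|\le C\eta_0Y(\eta_0)$, so
$\sd S_{g_1}\le C$ by \eqref{eq:dens}. Hence $\Var\#_{(-\infty,a]}\ge c\log N$.

\emph{The upper bound.} Apply Corollary~\ref{cor:rig} to $I=[-R,a]$ with a large
fixed $R$ and $\delta=\eta_0$. Here $m_\delta\le C$ by \eqref{eq:dens} and the
tail bound, so $\Var\#_I\le C\log N$. The particles below $-R$ make an
exponentially small contribution. The limit theorems now follow from
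Theorem~\ref{th:clt}.
\end{proof}

\appendix
\section{Classical inequalities}

\begin{theorem}\label{th:four}
Let $f_1,f_2,f_3,f_4\colon\Z^d\to[0,\infty)$. Suppose that one of the following
holds for all $x,y\in\Z^d$, the operations being taken coordinatewise:
\begin{itemize}
\item[(a)] $f_1(x)f_2(y)\le f_3(x\wedge y)f_4(x\vee y)$;
\item[(b)] $f_1(x)f_2(y)\le
f_3(\lfloor(x+y)/2\rfloor)\,f_4(\lceil(x+y)/2\rceil)$.
\end{itemize}
Then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$.
\end{theorem}

Case (a) is due to Ahlswede and Daykin \cite{AD}, and case (b) to Klartag and
Lehec \cite{KL}, see also \cite{HKS}. Case (a) contains Holley's inequality: if
probability measures on $\Z^d$ satisfy $P(x)P'(y)\le P(x\wedge y)P'(x\vee y)$,
then $P$ is stochastically dominated by $P'$. It also contains the FKG inequality:
if this condition holds with $P'=P$, then square integrable increasing functions
are nonnegatively correlated under $P$.

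We use Dudley's inequality in the following form \cite[Section~8.1]{Ve}. Let a
continuous process on an interval of length at most $2\pi$ satisfy
$\E e^{\theta(X_t-X_{t'})}\le e^{\kappa\theta^2|t-t'|}$ for all real $\theta$.
Then $\PP(\sup|X_t-X_{t'}|>D)\le Ce^{-cD^2}$, where $C$ and $c$ depend only on
$\kappa$.

Esseen's inequality \cite{CGS} states that independent centred variables with
$\sum\Var Y_m=s^2$ satisfy
\begin{equation}\label{eq:esseen}
d_1\Bigl(\sum Y_m,\,s\mathcal N\Bigr)\le Cs^{-2}\sum\E|Y_m|^3
\end{equation}
with an absolute constant $C$.

Bender's theorem \cite{Be} concerns integer-valued variables whose distributions
are log-concave with no internal zeros. If their variances tend to infinity and
they satisfy the central limit theorem, then they satisfy the local limit theorem
uniformly on $\Z$.

\begin{thebibliography}{99}
\small
\bibitem{AD} R.~Ahlswede, D.~E.~Daykin, An inequality for the weights of two
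families of sets, their unions and intersections, \emph{Z. Wahrsch. Verw.
Gebiete} 43 (1978).
\bibitem{BKM} J.~Baslingker, M.~Krishnapur, M.~Madiman, Log-concavity in
one-dimensional Coulomb gases and related ensembles, preprint (2024).
\bibitem{Be} E.~A.~Bender, Central and local limit theorems applied to asymptotic
enumeration, \emph{J. Combin. Theory Ser. A} 15 (1973).
\bibitem{BO} A.~Borodin, G.~Olshanski, Infinite random matrices and ergodic
measures, \emph{Comm. Math. Phys.} 223 (2001).
\bibitem{BG} G.~Borot, A.~Guionnet, Asymptotic expansion of $\beta$ matrix models
in the multi-cut regime, \emph{Forum Math. Sigma} 12 (2024).
\bibitem{BEY} P.~Bourgade, L.~Erd\H{o}s, H.-T.~Yau, Universality of general
$\beta$-ensembles, \emph{Duke Math. J.} 163 (2014); Edge universality of beta
ensembles, \emph{Comm. Math. Phys.} 332 (2014).
\bibitem{BMP} P.~Bourgade, K.~Mody, M.~Pain, Optimal local law and central limit
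theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} 390 (2022).
\bibitem{BNR} P.~Bourgade, A.~Nikeghbali, A.~Rouault, Ewens measures on compact
groups and hypergeometric kernels, \emph{S\'eminaire de Probabilit\'es XLIII}
(2011).
\bibitem{BSZ} P.~Bourgade, M.~Sodin, O.~Zeitouni, The Paley--Wiener excess and a
local law for the $\mathrm{Sine}_\beta$ process, arXiv:2611.12602.
\bibitem{BD} J.~Breuer, M.~Duits, The Nevai condition and a local law of large
numbers for orthogonal polynomial ensembles, \emph{Adv. Math.} 265 (2014).
\bibitem{CGS} L.~H.~Y.~Chen, L.~Goldstein, Q.-M.~Shao, \emph{Normal Approximation
by Stein's Method}, Springer, 2011.
\bibitem{CL} O.~Costin, J.~L.~Lebowitz, Gaussian fluctuation in random matrices,
\emph{Phys. Rev. Lett.} 75 (1995).
\bibitem{G1} S.~M.~Gorbunov, Unitary transform diagonalizing the confluent
hypergeometric kernel, arXiv preprint (2025).
\bibitem{G2} S.~M.~Gorbunov, Central limit theorem for the determinantal point
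process with the confluent hypergeometric kernel, arXiv:2505.16069.
\bibitem{G3} S.~M.~Gorbunov, Gessel-type expansion for the circular
$\beta$-ensemble and central limit theorem for the sine-$\beta$ process for
$\beta\le2$, arXiv:2510.15172.
\bibitem{HKS} D.~Halikias, B.~Klartag, B.~A.~Slomka, Discrete variants of
Brunn--Minkowski type inequalities, \emph{Ann. Fac. Sci. Toulouse Math.} 30
(2021).
\bibitem{J} K.~Johansson, On fluctuations of eigenvalues of random Hermitian
matrices, \emph{Duke Math. J.} 91 (1998).
\bibitem{KR} S.~Karlin, Y.~Rinott, Classes of orderings of measures and related
correlation inequalities I, \emph{J. Multivariate Anal.} 10 (1980).
\bibitem{K} R.~Killip, Gaussian fluctuations for $\beta$ ensembles, \emph{Int.
Math. Res. Not.} (2008).
\bibitem{KL} B.~Klartag, J.~Lehec, Poisson processes and a log-concave Bernstein
theorem, \emph{Studia Math.} 247 (2019).
\bibitem{KVV} E.~Kritchevski, B.~Valk\'o, B.~Vir\'ag, The scaling limit of the
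critical one-dimensional random Schr\"odinger operator, \emph{Comm. Math. Phys.}
314 (2012).
\bibitem{LV} Y.~Li, B.~Valk\'o, Operator level limit of the circular Jacobi
$\beta$-ensemble, \emph{Random Matrices Theory Appl.} 11 (2022).
\bibitem{MM} M.~Ma\"{\i}da, \'E.~Maurel-Segala, Free transport-entropy
inequalities for non-convex potentials and application to concentration for
random matrices, \emph{Probab. Theory Related Fields} 159 (2014).
\bibitem{NV} J.~Najnudel, B.~Vir\'ag, Uniform point variance bounds in classical
beta ensembles, \emph{Random Matrices Theory Appl.} 10 (2021).
\bibitem{PS} L.~Pastur, M.~Shcherbina, Bulk universality and related properties
of Hermitian matrix models, \emph{J. Stat. Phys.} 130 (2008), arXiv:0705.1050.
\bibitem{Sh} M.~Shcherbina, Fluctuations of linear eigenvalue statistics of
$\beta$ matrix models in the multi-cut regime, \emph{J. Stat. Phys.} 151 (2013).
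\bibitem{Shef} S.~Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\bibitem{So} A.~Soshnikov, Gaussian limit for determinantal random point fields,
\emph{Ann. Probab.} 30 (2002).
\bibitem{Ve} R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge
University Press, 2018.
\end{thebibliography}

\end{document}
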